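\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,bm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Zcal}{\mathcal{Z}}
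\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bw}{\bm{\omega}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\wtd}[1]{\widetilde{#1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}

\title[Multiple Eisenstein Series: Algebraic Independence at Algebraic Points]{Multiple Eisenstein Series in Positive Characteristic:\\ Algebraic Independence at Algebraic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all algebraic relations among the values of the multiple Goss sums of arbitrary rank at the period lattice of any Drinfeld module with algebraic coefficients. In rank two, this gives all algebraic relations among the values of the linear combinations of multiple Eisenstein series having algebraic $t$-expansion, at every point with algebraic $j$-invariant, and in particular at every CM point. In rank one, it specializes to Chang's direct sum theorem and the Todd--Thakur dimension formula for multiple zeta values. The proof uses no $t$-motives. It is based on a rapidly convergent algebraic recursion whose limit is the given Drinfeld module.
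\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classical story}
By an index we mean a finite, possibly empty, sequence $\fs=(s_1,\ldots,s_m)$ of positive integers. Its weight is $\wt(\fs)=s_1+\cdots+s_m$.

Multiple Eisenstein series (MES) are the sums of $\lambda_1^{-s_1}\cdots\lambda_m^{-s_m}$ over decreasing sequences of positive elements of an ordered lattice $\ZZ z+\ZZ$. They were introduced in \cite{GKZ06,Bac12}, and the algebra they generate links multiple zeta values with quasimodular forms. Bachmann and Kanno \cite{BK26} recently proved that this algebra of functions is graded by the weight.

The arithmetic question is which relations hold among the \emph{values} of these functions. For quasimodular forms it is answered by the following theorem.

\begin{thm}[Nesterenko \cite{Nes96}]\label{thm.Nes}
For every $z$ in the upper half-plane, at least three of $e^{2\pi iz}$, $E_2(z)$, $E_4(z)$, $E_6(z)$ are algebraically independent over $\QQ$. Here $E_k$ is the Eisenstein series of weight $k$ with constant term $1$.
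\end{thm}

Thus, if $j(z)$ is algebraic, this fact accounts for every relation among $e^{2\pi iz}$ and the values of quasimodular forms with algebraic Fourier coefficients. We know of no such statement for the remaining MES, even for the weight three series $\sum_{m,n\ge1}m^2e^{2\pi imnz}$ at $z=i$. This paper proves one over function fields.

\subsection{Function field analogue}
Let $\FF_q$ be a finite field of characteristic $p$. Put $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q(\!(1/\theta)\!)$, and let $A_+$ be the set of monic elements of $A$. We write $\CC_\infty$ for the completed algebraic closure of $K_\infty$, $\Kb\subseteq\CC_\infty$ for the algebraic closure of $K$, and $\wtd\pi$ for a Carlitz period. The exponential of a discrete $\FF_q$-subspace $V\subseteq\CC_\infty$ is $\exp_V(X)=X\prod_{0\ne\lambda\in V}(1-X/\lambda)$, which we also regard as a power series in the $q$-th power map $\tau$.

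Fix $r\ge1$ and put $Q=q^r$. Let $\wtd\Omega^r$ be the set of $\bw=(\omega_1,\ldots,\omega_r)\in\CC_\infty^r$ with $K_\infty$-linearly independent entries. The Drinfeld symmetric space $\Omega^r$ is the subset where $\omega_r=1$. The lattice $\Lambda_{\bw}=A\omega_1+\cdots+A\omega_r$ uniformizes a Drinfeld module
\[
\phi^{\bw}_\theta=\theta+g_1(\bw)\tau+\cdots+g_r(\bw)\tau^r,\qquad g_r(\bw)\neq0,
\]
and every Drinfeld module of rank $r$ over $\CC_\infty$ is of this form \cite[\S4]{Gos96}. We call $\bw$ \emph{algebraic} if all $g_i(\bw)$ lie in $\Kb$. Every CM point of $\Omega^r$ has an algebraic scalar multiple. With $\bw'=(\omega_2,\ldots,\omega_r)$, we set
\[
t(\bw)=\exp_{\Lambda_{\bw'}}(\omega_1)^{-1},\qquad g_i'(\bw)=g_i(\bw')\quad(1\le i<r).
\]
For $r=1$ we understand that $\Lambda_{\bw'}=0$ and $\phi^{\bw'}_a=a$.

\begin{df}[\cite{Che17,CCHT25}]
The multiple Goss sum (MGS) of rank $r$ and index $\fs$ is
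\[
G_r(\fs;\bw)=\sum_{\substack{a_1,\ldots,a_m\in A_+\\ \deg a_1>\cdots>\deg a_m}}\ \prod_{i=1}^m\ \sum_{\lambda\in\Lambda_{\bw'}}\frac1{(a_i\omega_1+\lambda)^{s_i}}.
\]
The MES of rank $r$ are given by $E_1=G_1$ and, for $r\ge2$, by
\begin{equation}\label{eq.Goss-expansion}
E_r(\fs;\bw)=\sum_{i=0}^mG_r(s_1,\ldots,s_i;\bw)\,E_{r-1}(s_{i+1},\ldots,s_m;\bw').
\end{equation}
The empty index gives the constant function $1$.
\end{df}

By \cite[Proposition~2.3]{CCHT25}, this agrees with the definition of MES as ordered lattice sums. A function $F$ on $\wtd\Omega^r$ is homogeneous of weight $w$ if $F(\lambda\bw)=\lambda^{-w}F(\bw)$. Thus $t$ has weight $1$, $g_i$ and $g_i'$ have weight $q^i-1$, and $G_r(\fs;\cdot)$ and $E_r(\fs;\cdot)$ have weight $\wt(\fs)$.

The numbers $\zeta_A(\fs)=G_1(\fs;1)$ are Thakur's multiple zeta values \cite{Tha04}, and their relations are known. The second part of the next theorem was conjectured by Todd and Thakur.

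\begin{thm}[\cite{Cha14}; \cite{ND21,CCM23,IKLNP24}]\label{thm.rank-one}
The $\Kb$-spaces $\Zcal_w$ spanned by the $\zeta_A(\fs)$ of weight $w$ form a direct sum, and
\[
\sum_{w\ge0}(\dim_{\Kb}\Zcal_w)X^w=\frac{1-X^q}{1-X-X^2-\cdots-X^q}.
\]
\end{thm}

Depth one was settled earlier by Chang and Yu \cite{CY07}, and Lai \cite{Lai26} deduced from Theorem~\ref{thm.rank-one} that multiple zeta values form a polynomial algebra. All of this rests on realizing $\zeta_A(\fs)$ as a period of a $t$-motive and applying the criterion of \cite{ABP04}.

For $r\ge2$ we know of no such realization, and the existing results on MES concern functions. These include the linear independence theorems of \cite{CCHT26a} and the direct sum theorem of Chang, Chen, Huang and Tsui \cite{CCHT26b}, which is the starting point of the present work. Results on values have been confined to modular and quasimodular functions; see for instance \cite{Yu86,Dio03,Cha12}. In particular, Ably, Denis and Recher \cite{ADR99} proved in rank two that $j$ and the parameter at infinity are never both algebraic, and Bosser and Pellarin \cite{BP08} conjectured an analogue of Theorem~\ref{thm.Nes}.

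\subsection{Main results and idea of proof}
Write $g=(g_1,\ldots,g_r)$ and $g'=(g_1',\ldots,g'_{r-1})$. Let $\Gcal^{(r)}$ be the $\Kb$-algebra of functions on $\wtd\Omega^r$ generated by $g'$ and all MGS of rank $r$. We will see that it contains $g_1,\ldots,g_r$.

\begin{thm}\label{thm.main}
Let $r\ge1$. The algebra $\Gcal^{(r)}$ has a basis $\Bcal\ni1$ over the polynomial ring $\Kb[g',g]$, consisting of homogeneous elements and satisfying
\begin{equation}\label{eq.count}
\sum_{F\in\Bcal}X^{\wt F}=\frac{1-X^Q}{1-X-X^2-\cdots-X^Q}\prod_{i=1}^r\bigl(1-X^{q^i-1}\bigr),
\end{equation}
such that the following hold for every algebraic $\bw\in\wtd\Omega^r$.
\begin{enumerate}
\item The $r$ numbers $g_1'(\bw),\ldots,g'_{r-1}(\bw),t(\bw)$ are algebraically independent over $\Kb$.
\item The numbers $F(\bw)$, $F\in\Bcal$, are linearly independent over the algebraic closure of $\Kb(g'(\bw),t(\bw))$ in $\CC_\infty$.
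\item The kernel of the evaluation map $\Gcal^{(r)}[t]\to\CC_\infty$ at $\bw$ is generated by the $r$ elements $g_i-g_i(\bw)$.
\end{enumerate}
\end{thm}

So the only relations among the values are the identities of functions and the equations defining the point, and there are no exceptional points. The case $r=1$, $\bw=\wtd\pi$ yields Theorem~\ref{thm.rank-one} (see Remark~\ref{rmk.rank-one}). In depth one we obtain the following extension of the theorem of Chang and Yu to every rank.

\begin{cor}\label{cor.depth-one}
If $\bw$ is algebraic, then $g_1'(\bw),\ldots,g'_{r-1}(\bw)$, $t(\bw)$ and the numbers $G_r(s;\bw)$ with $p\nmid s$ and $(q-1)\nmid s$ are algebraically independent over $\Kb$.
\end{cor}

In rank two, put $\wtd F(z)=F(\wtd\pi z,\wtd\pi)$ for $z\in\CC_\infty\setminus K_\infty$. Then $\wtd t$ is the usual parameter at infinity, $\wtd g_2$ is the normalized discriminant, and $j=\wtd g_1^{\,q+1}/\wtd g_2$. By an \emph{arithmetic MES} we mean a $\CC_\infty$-linear combination of the functions $E_2(\fs;(z,1))$ whose $\wtd t$-expansion has coefficients in $\Kb$. These form a $\Kb$-algebra $\Zcal^{\mathrm{ar}}$, whose $\CC_\infty$-span contains all MES of rank two.

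\begin{thm}\label{thm.rank-two}
Let $z\in\CC_\infty\setminus K_\infty$ with $j(z)\in\Kb$. The ideal of elements of $\Zcal^{\mathrm{ar}}[\,\wtd t\,]$ vanishing at $z$ is principal. It is generated by $\wtd g_1^{\,q+1}-j(z)\wtd g_2$ if $j(z)\ne0$, and by $\wtd g_1$ if $j(z)=0$.
\end{thm}

For example, if $q>2$ and $z$ is a CM point, then $\wtd t(z)$, $\wtd g_2(z)$ and $\sum_{a\in A_+}\wtd t(az)$ are algebraically independent. The last number is an analogue of $\sum_{n\ge1}(e^{2\pi n}-1)^{-1}$.

The individual series $E_r(\fs;\cdot)$ have MES of lower rank in their coefficients. For their values we find the dimension up to a bounded factor. Let $\beta_r\in(1,2)$ be defined by $\sum_{i=1}^Q\beta_r^{-i}=1$.

\begin{thm}\label{thm.growth}
There are $C_1,C_2>0$, depending only on $q$ and $r$, with the following property. If $\bfz\in\Omega^r$ has an algebraic scalar multiple, then for all $w\ge0$,
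\[
C_1\beta_r^w\le\dim_{\Kb}\operatorname{span}_{\Kb}\{E_r(\fs;\bfz)\mid\wt(\fs)\le w\}\le C_2\beta_r^w .
\]
\end{thm}

\begin{rmk}
For $r\ge2$ we do not determine this last dimension exactly. Theorem~\ref{thm.main} does not address relations between the values of MGS of rank $r$ at $\bw$ and the values of non-modular MES of rank $r-1$ at $\bw'$.
\end{rmk}

Here is the plan of the proof. We build $\Lambda_{\bw}$ from $\Lambda_{\bw'}$ by adjoining $\omega_1,\theta\omega_1,\theta^2\omega_1,\ldots$ one at a time. This produces an orbit of a rational self-map $\sigma$ of affine $(r+1)$-space, which starts at $(g',0,t)$ and converges to $(g,0)$. The MGS are iterated sums along this orbit (\S\ref{sec.prelim}). When the limit is algebraic, the points attracted to it form a formal curve over $\Kb$, and in \S\ref{sec.functions} we find all relations among the iterated sums on that curve. In \S\ref{sec.trans} we show that evaluation at the starting point lowers the transcendence degree by at most one. Since one coordinate of the starting point is $0$, there is no room for another relation (\S\ref{sec.proofs}).

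The transcendence argument has the same general shape as Nesterenko's, with the differential equations replaced by the inseparability of $\sigma$. The latter supplies Cartier operators of the kind used in \cite{Chr79,Bec94}, and the decisive point is that they do not raise weights. The descent on dimension in the multiplicity estimate goes back to Nesterenko and Nishioka \cite{Nes96,Nis96}, and Proposition~\ref{prop.independent} adapts a familiar argument for iterated integrals \cite{DDMS11}. For $r=1$ our recursion amounts to Thakur's fundamental relation \cite{Tha09}. The map $\sigma$ resembles Drinfeld's partial Frobenius \cite{Dri87}, but we make no use of shtukas.

\section{Preliminaries}\label{sec.prelim}

This section introduces the recursion, expresses MGS through it, and collects the standard tools needed later.

\subsection{The recursion attached to a lattice}
For $\bw\in\wtd\Omega^r$ and $d\ge0$, put
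\[
V_d=\Lambda_{\bw'}+\sum_{0\le i<d}\FF_q\theta^i\omega_1,\qquad e_d=\exp_{V_d},\qquad u_d=e_d(\theta^d\omega_1)^{-1}\ne0 .
\]
In the twisted ring $\CC_\infty[\![\tau]\!]$ write
\[
\psi_d=e_d\,\theta\, e_d^{-1}=\theta+\sum_{n\ge1}x_{n,d}\tau^n,
\]
and set $\xi_d=(x_{1,d},\ldots,x_{r,d},u_d)\in\CC_\infty^{r+1}$.

\begin{lem}\label{lem.recursion}
We have $\xi_0=(g'(\bw),0,t(\bw))$ and $\xi_d\to(g(\bw),0)$. Moreover, for all $d\ge0$:
\begin{enumerate}
\item $\psi_{d+1}=(1-u_d^{q-1}\tau)\psi_d(1-u_d^{q-1}\tau)^{-1}$;
\item $x_{n,d+1}u_{d+1}=u_d^{q^n}$ for every $n\ge r$;
\item $u_d=\sum_{a\in A_+,\,\deg a=d}\phi_a^{\bw'}(1/t(\bw))^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
The formula $\exp_V(X)^{-1}=\sum_{\lambda\in V}(X+\lambda)^{-1}$ gives (iii). It also gives $u_d\to0$, because the cosets $\theta^d\omega_1+V_d$ are disjoint subsets of the discrete set $\Lambda_{\bw}$. The first sentence now follows from $\psi_0=\phi^{\bw'}_\theta$ and the coefficientwise convergence $e_d\to\exp_{\Lambda_{\bw}}$. Comparing zeros shows that $e_{d+1}=(1-u_d^{q-1}\tau)e_d$, whence (i).

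The zero set of $e_{d+1}(\theta X)$ is $\theta^{-1}V_{d+1}$, which contains $V_d$ with index $q^r$. Hence $e_{d+1}\theta=De_d$ for a polynomial $D=\sum_{i=0}^rD_i\tau^i$. Evaluating at $\theta^d\omega_1$ gives $D(1/u_d)=1/u_{d+1}$. Now
\[
\psi_{d+1}=D\,(1-u_d^{q-1}\tau)^{-1}=D\sum_{j\ge0}u_d^{q^j-1}\tau^j .
\]
For $n\ge r$ the coefficient of $\tau^n$ is $\sum_{i}D_iu_d^{q^n-q^i}=u_d^{q^n}D(1/u_d)$, which proves (ii).
\end{proof}

\subsection{The map \texorpdfstring{$\sigma$}{sigma} and its Cartier operators}
Consider the graded polynomial rings
\[
B=\Kb[x_1,\ldots,x_r,u]\ \supseteq\ B_0=\Kb[x_1,\ldots,x_r,v],\qquad v=x_ru,
\]
where $\wt x_i=q^i-1$ and $\wt u=1$, so that $\wt v=Q$. The weight of a polynomial is the largest weight of its monomials. Define $x_i^+\in A[x,u]$ by
\[
\theta+\sum_{i=1}^rx_i^+\tau^i\equiv(1-u^{q-1}\tau)\Bigl(\theta+\sum_{i=1}^rx_i\tau^i\Bigr)(1-u^{q-1}\tau)^{-1}\pmod{\tau^{r+1}}.
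\]
Then $x_i^+$ is homogeneous of weight $q^i-1$, and $x_i^+-x_i\in uA[x_1,\ldots,x_{i-1},u]$. So $x_i\mapsto x_i^+$ defines a graded $A[u]$-automorphism of $A[x,u]$. Let
\[
\sigma:B_0\to B,\qquad x_i\mapsto x_i^+,\quad v\mapsto u^Q,
\]
be the resulting injective homomorphism of graded $\Kb$-algebras. Note that $(1-\sigma)B_0\subseteq uB$. By Lemma~\ref{lem.recursion},
\begin{equation}\label{eq.shift}
(\sigma b)(\xi_d)=b(\xi_{d+1})\qquad(b\in B_0).
\end{equation}
Since $\sigma B_0=\Kb[x^+,u^Q]$, every $a\in B$ has a unique expression
\begin{equation}\label{eq.Cartier}
a=\sum_{j=0}^{Q-1}u^j\sigma(\kappa_ja),\qquad\kappa_ja\in B_0 .
\end{equation}
The \emph{Cartier operator} $\kappa_j$ is $\Kb$-linear and homogeneous of degree $-j$.

Now fix $c=(c_1,\ldots,c_r)\in\Kb^r$ with $c_r\ne0$, and let $\widehat B=\Kb[\![x-c,u]\!]=\Kb[\![x-c,v]\!]$. Setting $\sigma u=u^Q/x_r^+$ extends $\sigma$ to a continuous endomorphism of $\widehat B$ with $\sigma^d(u\widehat B)\subseteq u^{Q^d}\widehat B$. Hence $\sigma^dx_i$ converges to a $\sigma$-invariant element $x_i^\infty\in x_i+u\widehat B$. We obtain a homomorphism
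\[
\iota:B\longrightarrow\widehat B/(x_1^\infty-c_1,\ldots,x_r^\infty-c_r)=\Kb[\![u]\!],
\]
which is the restriction to the formal curve mentioned in the introduction. The map $\sigma$ induces an endomorphism of $\Kb(\!(u)\!)$ multiplying the $u$-adic order by $Q$. Consequently its fixed field is $\Kb$, and
\begin{equation}\label{eq.order}
\ord\sum_{j=0}^{Q-1}u^j\sigma(y_j)=\min_j\,(j+Q\ord y_j)\qquad(y_j\in\Kb(\!(u)\!)).
\end{equation}

\subsection{Iterated sums and multiple Goss sums}
A \emph{word} of length $m$ is a sequence $\bff=(f_1,\ldots,f_m)$ of elements of $uB$, called its letters. We attach to it a function on $\wtd\Omega^r$ and a power series:
\[
I(\bff;\bw)=\sum_{d_1>\cdots>d_m\ge0}\ \prod_{i=1}^mf_i(\xi_{d_i}),\qquad
I(\bff)=\sum_{d_1>\cdots>d_m\ge0}\ \prod_{i=1}^m\sigma^{d_i}\iota(f_i)\in\Kb[\![u]\!].
\]
The empty word gives $1$. Both are multilinear in the letters and obey the \emph{harmonic product} rule: the product of the sums attached to two words is the total of the sums attached to their shuffles, plus the sums attached to shorter words in which some pairs of letters have been multiplied. If $\bff f$ denotes $\bff$ followed by the letter $f$, then
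\begin{equation}\label{eq.difference}
I(\bff f)=\sigma I(\bff f)+\iota(f)\,\sigma I(\bff).
\end{equation}

\begin{lem}\label{lem.MGS}
There are homogeneous $\gamma_s\in uB$ of weight $s$ with $G_r(\fs;\bw)=I(\gamma_{s_1},\ldots,\gamma_{s_m};\bw)$. The algebra $\Gcal^{(r)}$ is the $\Kb[g']$-span of the MGS, and also the $\Kb[g']$-span of all $I(\bff;\cdot)$. It contains $g_1,\ldots,g_r$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.recursion}(ii), $x_{n,d}=(x_rv^{q^{n-r}-1})(\xi_d)$ for $n\ge r$; for $d=0$ both sides vanish. Solving $e_d\theta=\psi_de_d$ recursively, we find that the coefficient of $\tau^n$ in $e_d$ is $\alpha_n(\xi_d)$. Here $\alpha_n\in B$ is homogeneous of weight $q^n-1$ and independent of $d$ and $\bw$, with $\alpha_0=1$ and $\alpha_n\in(x_1,\ldots,x_r)$ for $n\ge1$. Put $\gamma_1=u$ and $\gamma_s=u\sum_{q^n<s}\alpha_n\gamma_{s-q^n}$ for $s>1$. This is the recursion for the Goss polynomials of $V_d$ \cite[\S3]{Gek88}, so
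\[
\gamma_s(\xi_d)=\sum_{\lambda\in V_d}(\theta^d\omega_1+\lambda)^{-s}.
\]
This proves the first assertion. Also $\gamma_s$ is monic of degree $s$ in $u$, so the $\gamma_s$ form a $\Kb[x]$-basis of $uB$.

Let $I_{<d}(\bff)$ be the part of $I(\bff;\bw)$ with $d_1<d$, viewed as a function of $(d,\bw)$. Let $S_w$ be the $\Kb$-span of the functions $a(g')I_{<d}(\bff)$, where $a$ and the letters are homogeneous of total weight $w$. The harmonic product gives $S_wS_{w'}\subseteq S_{w+w'}$, and
\begin{equation}\label{eq.x-sum}
x_{i,d}=g_i'+I_{<d}(x_i^+-x_i)\in S_{q^i-1}\qquad(g_r':=0).
\end{equation}
We claim that the words with letters among the $\gamma_s$ suffice to span $S_w$. By linearity we need only consider $I_{<d}(\bff)$ with $f_1=b(x)\gamma_s$, and this equals
\[
\sum_{k<d}\gamma_s(\xi_k)\cdot b(\xi_k)I_{<k}(f_2,\ldots,f_m).
\]
As a function of $(k,\bw)$, the product $b(\xi_k)I_{<k}(f_2,\ldots,f_m)$ lies in some $S_{w'}$ with $w'<w$. So the claim follows by induction on $w$. The remaining assertions follow on letting $d\to\infty$ in the claim, in the harmonic product and in \eqref{eq.x-sum}.
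\end{proof}

\begin{lem}\label{lem.reduction}
Let $\Hcal\subseteq uB$ span $uB$ modulo $(1-\sigma)B_0$ over $\Kb$, and let $\bff$ be a word of length $m$. Then $I(\bff)$ is an $\iota(B)$-linear combination of the $I(\bfh)$, and $I(\bff;\cdot)$ is a $\Kb[g',g]$-linear combination of the $I(\bfh;\cdot)$, where $\bfh$ runs over the words of length at most $m$ with letters in $\Hcal$.
\end{lem}

\begin{proof}
By multilinearity and induction on $m$, it suffices to shorten a word in which some letter is $f_i=b-\sigma b$ with $b\in B_0$. Write $f^{[d]}$ for $\sigma^d\iota(f)$ in the first case and for $f(\xi_d)$ in the second. The sum over $d_i$ telescopes, by \eqref{eq.shift} in the second case:
\[
\sum_{d_{i-1}>d_i>d_{i+1}}f_i^{[d_i]}=(\sigma b)^{[d_{i+1}]}-b^{[d_{i-1}]}.
\]
The two terms are absorbed into the letters $f_{i+1}$ and $f_{i-1}$. If $i=m$, the first term is instead the coefficient $b^{[0]}$, which lies in $\iota(B)$, respectively in $\Kb[g']$ because $v(\xi_0)=0$. If $i=1$, the second term is instead the coefficient $\lim_db^{[d]}$, which lies in $\Kb$, respectively in $\Kb[g]$.
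\end{proof}

\subsection{Degrees and heights}\label{sec.tools}
The degree of a closed subset of affine $n$-space over $\Kb$ is the sum of the degrees of its irreducible components. We use three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item $\deg(V\cap V')\le\deg V\cdot\deg V'$ \cite[Theorem~1]{Hei83}.
\item An irreducible $V$ is the zero set of polynomials of degree at most $\deg V$ \cite[Proposition~3]{Hei83}.
\item Let $S$ be a set of polynomials of degree at most $D$, where $D\ge3$. If $F$ vanishes on the zero set of $S$, then $F^{D^n}$ lies in the ideal generated by $S$ \cite{Kol88,Jel05}.
\end{enumerate}

Next, let $L$ be a finitely generated extension of $\FF_q$ of transcendence degree $n\ge1$. Fix a normal model $\mathcal Y$ of $L$, embedded as a closed subvariety of a projective space over the field of constants. For a prime divisor $\fp$ of $\mathcal Y$, put $\log|y|_\fp=-\deg(\fp)\ord_\fp(y)$. The height $\hgt(y)=\sum_\fp\log\max(1,|y|_\fp)$ is subadditive on sums and products, and $\hgt(1/y)=\hgt(y)$ by the product formula.

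\begin{lem}\label{lem.RR}
There is a constant $C$ such that, for all real numbers $T_\fp\ge1$, almost all equal to $1$,
\[
\dim_{\FF_q}\{y\in L\mid|y|_\fp\le T_\fp\text{ for all }\fp\}\le C\Bigl(1+\sum_\fp\log T_\fp\Bigr)^n .
\]
\end{lem}

\begin{proof}
The space is $H^0(\mathcal Y,\mathcal O(D))$ for an effective Weil divisor $D$ with $\deg D\le\sum_\fp\log T_\fp$. Extend the constants to $\overline{\FF}_q$ and choose a smooth point outside $D$, with maximal ideal $\mathfrak m$. For a nonzero section $y$, the effective divisor $\operatorname{div}(y)+D$ has multiplicity at most $\deg D$ at this point. So the sections inject into $\mathcal O/\mathfrak m^{1+\deg D}$, which has dimension $\binom{n+\deg D}{n}$.
\end{proof}

\section{The algebra of iterated sums}\label{sec.functions}

We keep $c\in\Kb^r$ with $c_r\neq0$, and let $\Rcal\subseteq\Kb[\![u]\!]$ be the $\iota(B)$-span of all $I(\bff)$. It is a ring by the harmonic product. We show that it is free over $B$ and has integral fibers.

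\subsection{Coboundaries and \texorpdfstring{$p$}{p}-th powers}

\begin{lem}\label{lem.pth}
Let $b\in B_0$. If $b-\sigma b$ is a $p$-th power in $B$, then $b$ is a $p$-th power in $B_0$. If $b=\sigma b$, then $b\in\Kb$.
\end{lem}

\begin{proof}
Write $b-\sigma b=f^p$, so that $f\in uB$, and let $b_0\in\Kb[x]$ be obtained from $b$ by setting $v=0$. Summing over the points $\xi_d$ gives
\[
b_0(g'(\bw),0)-b_0(g(\bw))=I(f;\bw)^p .
\]
The MGS are locally uniform limits of rational functions of $\bw$, so $I(f;\cdot)$ is analytic by Lemma~\ref{lem.MGS}. As $g'$ does not depend on $\omega_1$, we get $\partial b_0(g)/\partial\omega_1=0$. Since $g$ is symmetric in $\omega_1,\ldots,\omega_r$, all partial derivatives of $b_0(g)$ vanish.

The Jacobian of $\bw\mapsto g(\bw)$ is invertible. Indeed, a tangent vector $\sum_i\delta_i\,\partial/\partial\omega_i$ that kills $g_1,\ldots,g_r$ kills all coefficients of $\exp_{\Lambda_{\bw}}$, which are polynomials in $g$. Applying it to the identity $\exp_{\Lambda_{\bw}}(\omega_i)=0$ then gives $\delta_i=0$. The image of $g$ is Zariski dense, so all partial derivatives of the polynomial $b_0$ vanish. Hence $b_0=b_1^p$ with $b_1\in\Kb[x]$.

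Replacing $b$ by $b-b_1^p$ and $f$ by $f-b_1+\sigma b_1$, we may assume $b\in vB_0$. Then $\sigma^db\to0$ in $\widehat B$, and so $b=(\sum_{d\ge0}\sigma^df)^p$ in $\widehat B=\Kb[\![x-c,v]\!]$. Thus the partial derivatives of $b$ with respect to $x_1,\ldots,x_r,v$ vanish, and $b$ is a $p$-th power in $B_0$.

If $b=\sigma b$, then $b$ has a $p$-th root in $B_0$, which is again invariant. Hence $b$ is a $p^e$-th power for all $e$, and is therefore constant.
\end{proof}

By Lemma~\ref{lem.pth}, the map $f\mapsto f^p$ is injective on the graded space $uB/(1-\sigma)B_0$. It therefore preserves linear independence over the perfect field $\Kb$.

If $(q-1)\nmid s$, the class of $\gamma_s$ in this space is nonzero. Otherwise $\gamma_s=b-\sigma b$ with $b$ homogeneous of weight $s$. As $q-1$ divides each $\wt x_i$, we have $b\in vB_0$, and telescoping gives $G_r(s;\cdot)=0$. This is impossible, since $G_r(s;(\omega_1,\theta^n\bw'))\to\zeta_A(s)\omega_1^{-s}\ne0$ as $n\to\infty$.

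By induction on the weight we can thus choose a set $\Hcal\subseteq uB$ of homogeneous elements, independent of $c$, such that:
\begin{itemize}
\item $\Hcal$ is a basis of a complement of $(1-\sigma)B_0$ in $uB$;
\item $h^p\in\Hcal$ whenever $h\in\Hcal$;
\item $\gamma_s\in\Hcal$ whenever $p\nmid s$ and $(q-1)\nmid s$.
\end{itemize}
Let $\Hcal^*$ be the set of words with letters in $\Hcal$, weighted by the sum of the weights of their letters. Put $\Pi=\prod_{i=1}^r(1-X^{q^i-1})$. Since the kernel of $1-\sigma$ on $B_0$ is $\Kb$,
\[
1-\sum_{h\in\Hcal}X^{\wt h}=\frac1\Pi\Bigl(\frac1{1-X^Q}-\frac X{1-X}\Bigr)=\frac{1-X-\cdots-X^Q}{(1-X^Q)\,\Pi}.
\]
Taking reciprocals, we get
\begin{equation}\label{eq.words}
\sum_{\bfh\in\Hcal^*}X^{\wt\bfh}=\frac{(1-X^Q)\,\Pi}{1-X-\cdots-X^Q}.
\end{equation}

\subsection{Linear independence on the formal curve}

\begin{lem}\label{lem.stable}
A nonzero $\Kb$-subspace of $B$ that is stable under all $\kappa_j$ contains $1$.
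\end{lem}

\begin{proof}
Let $w$ be the least weight of a nonzero element, and let $M$ be the finite-dimensional space of elements of weight at most $w$ in the subspace. Then $\kappa_0M\subseteq M$, and $\kappa_jM=0$ for $j\ge1$. So $a=\sigma(\kappa_0a)$ for all $a\in M$. Take an eigenvector $a\in M$ of $\kappa_0$, with eigenvalue $\lambda$. Then $\lambda\ne0$, $a\in B_0$ and $a=\lambda\sigma a$. If $u$ divided $a$, then $a=\lambda^d\sigma^da\in u^{Q^d}\widehat B$ for all $d$, which is absurd. Since $\sigma a\equiv a\pmod u$, it follows that $\lambda=1$. By Lemma~\ref{lem.pth}, $a$ is a nonzero constant.
\end{proof}

By \eqref{eq.Cartier} and \eqref{eq.order}, the kernel of $\iota:B\to\Kb[\![u]\!]$ is stable under the $\kappa_j$. It does not contain $1$, so it is zero. We may therefore regard $\Frac B$ as a $\sigma$-stable subfield of $\Kb(\!(u)\!)$.

\begin{lem}\label{lem.no-poles}
If $y\in\Frac B$ and $y-\sigma y\in B$, then $y\in B_0$.
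\end{lem}

\begin{proof}
Let $M=\{a\in B\mid ay\in B\}\neq0$. For $a\in M$, the element $b=a\,\sigma y$ lies in $B$ and equals $\sum_ju^j\sigma(y\,\kappa_ja)$. Such expressions are unique by \eqref{eq.order}, so $y\,\kappa_ja=\kappa_jb\in B_0$. Hence $M$ is stable under the $\kappa_j$, and $1\in M$ by Lemma~\ref{lem.stable}. Now take $a=1$ and $j=0$.
\end{proof}

\begin{prop}\label{prop.independent}
The series $I(\bfh)$, $\bfh\in\Hcal^*$, form a $B$-basis of $\Rcal$.
\end{prop}

\begin{proof}
They span by Lemma~\ref{lem.reduction}. Suppose that there is a nontrivial relation $\sum_{\bfh}a_{\bfh}I(\bfh)=0$ over $\Frac B$. Choose one whose maximal word length $m$ is least, and then with the fewest words of length $m$. Clearly $m\ge1$. We may assume that $a_{\bfh_0}=1$ for some $\bfh_0$ of length $m$. Rewrite the relation using \eqref{eq.difference} and subtract its image under $\sigma$. The result is
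\[
\sum_{\bfh}b_{\bfh}\,\sigma I(\bfh)=0,\qquad b_{\bfh}=a_{\bfh}-\sigma a_{\bfh}+\sum_{h\in\Hcal}a_{\bfh h}\,h .
\]
By \eqref{eq.difference} and induction, $\sigma I(\bfh)-I(\bfh)$ is a $B$-linear combination of the sums attached to proper initial segments of $\bfh$. So we have a new relation among the $I(\bfh)$ of length at most $m$. It has fewer words of length $m$, because $b_{\bfh}=a_{\bfh}-\sigma a_{\bfh}$ in length $m$ and $b_{\bfh_0}=0$. It must be trivial, and by unitriangularity all $b_{\bfh}$ vanish.

In length $m$ this says that $a_{\bfh}\in\Kb$. If $\bfh_1$ is $\bfh_0$ without its last letter, it also says that $\sigma a_{\bfh_1}-a_{\bfh_1}=\sum_ha_{\bfh_1h}h$, a nontrivial $\Kb$-linear combination of elements of $\Hcal$. By Lemma~\ref{lem.no-poles} this combination lies in $(1-\sigma)B_0$, contrary to the choice of $\Hcal$.
\end{proof}

\begin{prop}\label{prop.domain}
For every homomorphism from $B$ to a field $\LL$, the ring $\Rcal\otimes_B\LL$ is an integral domain.
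\end{prop}

\begin{proof}
Let $F=\sum a_{\bfh}I(\bfh)$ and $F'=\sum a'_{\bfh}I(\bfh)$ be nonzero elements, and let $\bfh_0$ and $\bfh_0'$ be words of maximal length occurring in $F$ and $F'$. Write $\bfh^{p^e}\in\Hcal^*$ for the word obtained by raising every letter of $\bfh$ to the power $p^e$. Then $F^{p^e}=\sum a_{\bfh}^{p^e}I(\bfh^{p^e})$. For large $e$, comparison of weights shows that no letter occurs in both $F^{p^e}$ and $F'$.

By the harmonic product and Lemma~\ref{lem.reduction}, only shuffles of words of maximal length contribute to the coefficient of the concatenation $\bfh_0^{p^e}\bfh_0'$ in $F^{p^e}F'$. As the two sets of letters are disjoint, exactly one shuffle does. This coefficient is therefore $a_{\bfh_0}^{p^e}a'_{\bfh_0'}\ne0$, and so $FF'\ne0$.
\end{proof}

\section{A lower bound for the transcendence degree}\label{sec.trans}

In this section $\bw$ is algebraic and $c=g(\bw)$. Let $\Wcal$ be a finite set of nonempty words whose letters are monomials in $x,u$ divisible by $u$. Assume that $\Wcal$ contains the nonempty initial segments of its members. Consider the graded rings
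\[
P_A=A[x,u,Y_{\bff}\ (\bff\in\Wcal)],\qquad P=P_A\otimes_A\Kb,\qquad\wt Y_{\bff}=\textstyle\sum_i\wt f_i,
\]
and put $Y_\varnothing=1$. We extend $\iota$ to $P$ by $\iota(Y_{\bff})=I(\bff)$. For $d\ge0$, let $\ev_d:P\to\CC_\infty$ be the $\Kb$-algebra homomorphism sending $(x,u)$ to $\xi_d$ and $Y_{\bff}$ to the part of the sum $I(\bff;\bw)$ in which all $d_i\ge d$. Our goal is the following theorem.

\begin{thm}\label{thm.trdeg}
We have $\ker\iota\subseteq\ker\ev_0$ and $\trdeg_{\Kb}\ev_0(P)\ge\trdeg_{\Kb}\iota(P)-1$.
\end{thm}

The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $q$, $\bw$ and $\Wcal$, which may change from line to line.

\subsection{Expansion by Cartier operators}
Let $\rho$ be the graded $A[u]$-automorphism of $P_A$ defined by
\[
\rho(x_i^+)=x_i,\qquad\rho(Y_{\bff f})=Y_{\bff f}+\rho(f)Y_{\bff},
\]
and extend it to $P$. One checks on the generators $x_i^+$, $u$, $Y_{\bff}$ that
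\begin{equation}\label{eq.rho}
\ev_dF=(\rho F)(\ev_{d+1}x,\,u_d,\,\ev_{d+1}Y),\qquad\iota F=(\rho F)(\sigma\iota x,\,u,\,\sigma\iota Y).
\end{equation}
If $\rho F=\sum_nF_n(x,Y)u^n$, we put $\kappa_jF=\sum_iF_{j+Qi}(x,Y)v^i$ for $0\le j<Q$. This extends the Cartier operators to $P$. As $\ev_{d+1}v=u_d^Q$ and $\sigma v=u^Q$, we obtain
\begin{equation}\label{eq.one-step}
\ev_dF=\sum_{j=0}^{Q-1}u_d^j\ev_{d+1}(\kappa_jF),\qquad\iota F=\sum_{j=0}^{Q-1}u^j\sigma\iota(\kappa_jF).
\end{equation}
Let $P(N,H)$ be the $\FF_q$-space of elements of $P_A$ of weight at most $N$ and of degree at most $H$ in $\theta$. It is zero for $N<0$. Since $\rho$ is a graded homomorphism of $A$-algebras,
\begin{equation}\label{eq.size}
\kappa_jP(N,H)\subseteq P(N-j,H+CN).
\end{equation}

For $J=j_0+j_1Q+\cdots+j_{n-1}Q^{n-1}$ with $0\le j_i<Q$, put $\kappa_{J,n}=\kappa_{j_{n-1}}\cdots\kappa_{j_0}$. Write $\ord F$ for $\ord\iota F$. By \eqref{eq.order} and \eqref{eq.one-step},
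\begin{equation}\label{eq.order-n}
\ord F=\min_{0\le J<Q^n}\bigl(J+Q^n\ord\kappa_{J,n}F\bigr).
\end{equation}
Let $\varepsilon(F)=F(c,0,0)$ be the constant term of $\iota F$. As $\varepsilon\kappa_0=\varepsilon$, the number $a_J(F)=\varepsilon(\kappa_{J,n}F)\in\Kb$ is the same for all $n$ with $Q^n>J$. It vanishes if the digit sum $\sum_ij_i$ exceeds the weight of $F$. By \eqref{eq.order-n}, $\ord F$ is the least $J$ with $a_J(F)\ne0$, and is infinite if there is none.

For large $d$ we have $|x_{r,d+1}|=|c_r|$, so $|u_{d+1}|=|u_d|^Q/|c_r|$. Since $u_d\to0$, there is $\eta>0$ with
\begin{equation}\label{eq.decay}
\log|u_d|=-\eta Q^d+O(1).
\end{equation}

\begin{lem}\label{lem.expansion}
For $F\in P$ and $k\ge0$,
\[
\ev_kF=\lim_{n\to\infty}\sum_{0\le J<Q^n}a_J(F)\,u_k^{j_0}u_{k+1}^{j_1}\cdots u_{k+n-1}^{j_{n-1}}.
\]
In particular, $\ker\iota\subseteq\ker\ev_0$.
\end{lem}

\begin{proof}
By linearity assume $F\in P(N,0)$ with $N\geq1$. By \eqref{eq.one-step}, the $n$-th sum becomes exactly $\ev_kF$ if $a_J(F)=\varepsilon(\kappa_{J,n}F)$ is replaced by $\ev_{k+n}(\kappa_{J,n}F)$. Only those $J$ with digit sum at most $N$ contribute, so the monomials in the $u_d$ have absolute value at most $C^N$.

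For each variable $X$ of $P$ we have $|\ev_dX-\varepsilon X|\le C\sup_{i\ge d}|u_i|$, because $x_l^+-x_l$ and all letters are divisible by $u$. Moreover $\kappa_{J,n}F\in P(N,CNn)$. So the replacement changes the sum by at most $C^{N(n+1)}\sup_{i\ge k+n}|u_i|$, which tends to $0$ by \eqref{eq.decay}.
\end{proof}

\subsection{A multiplicity estimate}

\begin{prop}\label{prop.mult}
Let $N\ge3$. If $F\in P$ has weight at most $N$ and $\iota F\ne0$, then $\ord F\le N^C$.
\end{prop}

\begin{proof}
Let $n$ be the number of variables of $P$ and $w_0$ their largest weight. For a closed subset $V$ of affine $n$-space, let $o(V)$ be the least value of $\ord$ on the ideal of $V$. Then $o(\varnothing)=0$, $o$ is nondecreasing with respect to inclusion, and $o(V\cup V')\le o(V)+o(V')$. If $V$ is the zero set of a set $S$ of polynomials of degree at most $D$, where $D\ge3$, then (F3) gives
\begin{equation}\label{eq.Loj}
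\min_{G\in S}\ord G\le D^n\,o(V).
\end{equation}

We claim that $o(V)\le D^C$ whenever $o(V)<\infty$, $\deg V\le D$ and $D\ge3$. We argue by induction on $\dim V$, starting from the empty set. As $V$ has at most $D$ components, we may assume that it is irreducible and that $o(V)>0$.

Let $S$ be the set of polynomials of weight at most $w_0D$ that vanish on $V$. Its zero set is $V$ by (F2). Choose $G\in S$ of least order. This order is positive, and it is finite by \eqref{eq.Loj}. By \eqref{eq.order-n}, some $G'=\kappa_jG$ satisfies
\[
\ord G'=\lfloor\ord G/Q\rfloor<\ord G .
\]
So $G'\notin S$. But $G'$ has weight at most $w_0D$, and hence it does not vanish on $V$. The zero set $V'\subseteq V$ of $S\cup\{G'\}$ therefore has smaller dimension than $V$, and $\deg V'\le w_0D^2$ by (F1). Applying \eqref{eq.Loj} to $S\cup\{G'\}$, we get
\[
o(V)\le\ord G<Q(1+\ord G')\le Q\bigl(1+(w_0D)^n\,o(V')\bigr).
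\]
The claim follows from the induction hypothesis for $V'$.

Finally let $V$ be the zero set of $F$. Then $o(V)\le\ord F<\infty$ and $\deg V\le N$, so $\ord F\le N^no(V)\le N^C$ by \eqref{eq.Loj} and the claim.
\end{proof}

\subsection{Non-vanishing}
For a large integer $N$, let $k$ be the least integer with $Q^k\ge N(\log N)^2$. Define the $\FF_q$-linear map
\[
\Theta_N:P(N,N)\longrightarrow\CC_\infty^{Q^k},\qquad F\longmapsto\bigl(\ev_k(\kappa_{J,k}F)\bigr)_{0\le J<Q^k}.
\]
It plays the role of the first $Q^k$ Taylor coefficients at $\xi_0$.

\begin{prop}\label{prop.nonvanishing}
For all sufficiently large $N$, we have $\ker\Theta_N\subseteq\ker\iota$.
\end{prop}

\begin{proof}
Let $F\in P(N,N)$ with $\iota F\ne0$. By \eqref{eq.order-n}, one of the polynomials $\kappa_{J,k}F$, say $G$, has finite order $J_0$. We show that $\ev_kG\ne0$. By \eqref{eq.size} and Proposition~\ref{prop.mult}, we have $G\in P(N,CN\log N)$ and $J_0\le N^C$.

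Let $J\ge J_0$ with $a_J(G)\ne0$. By \eqref{eq.size}, $a_J(G)$ is a polynomial over $\FF_q$ in $\theta,c_1,\ldots,c_r$ whose total degree is at most
\[
CN\bigl(\log N+\log(J+1)\bigr)\le CN(\log N+J-J_0).
\]
The product formula in the global field $K(c_1,\ldots,c_r)$ then gives
\[
\bigl|\log|a_J(G)|\bigr|\le CN(\log N+J-J_0).
\]
Let $T_J=a_J(G)u_k^{j_0}u_{k+1}^{j_1}\cdots$ be the corresponding term in Lemma~\ref{lem.expansion}. The digit sum of $J$ is at most $N$, so \eqref{eq.decay} gives
\[
\log|T_J|=-\eta Q^kJ+O\bigl(N(\log N+J-J_0)\bigr).
\]
For $J>J_0$ and $N$ large, it follows that
\[
\log|T_J|-\log|T_{J_0}|\le-(J-J_0)(\eta Q^k-CN\log N)\le-1 .
\]
Hence $|\ev_kG|=|T_{J_0}|\ne0$.
\end{proof}

\subsection{The rank of \texorpdfstring{$\Theta_N$}{Theta}}
Let $\delta=\trdeg_{\Kb}\ev_0(P)$ and $L=\Frac\ev_0(P_A)$. The field $L$ is finitely generated over $\FF_q$, of transcendence degree $\delta+1$. We use the notation of \S\ref{sec.tools} for it.

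\begin{lem}\label{lem.height}
We have $\ev_d(P_A)\subseteq L$ for all $d$. Let $M_{d,\fp}$ be the maximum of $1$, $|\theta|_\fp$ and the numbers $|\ev_iX|_\fp$, where $0\le i\le d+1$ and $X$ is a variable of $P$. Then
\[
\sum_\fp\log M_{d,\fp}\le C(d+1)Q^d .
\]
\end{lem}

\begin{proof}
The field $L$ contains $\theta$, $g'(\bw)$ and $t(\bw)$, and $\phi^{\bw'}_\theta(X)$ has degree $q^{r-1}$. By iteration, for $a\in A_+$ of degree $d$,
\[
|\phi_a^{\bw'}(1/t(\bw))|_\fp\le\max\bigl(1,|\theta|_\fp,|g_1'(\bw)|_\fp,\ldots,|g_{r-1}'(\bw)|_\fp,|1/t(\bw)|_\fp\bigr)^{(d+1)q^{(r-1)d}}.
\]
There are $q^d$ such $a$. So Lemma~\ref{lem.recursion}(iii) gives $u_d\in L$ and $\hgt(u_d)\le C(d+1)Q^d$.

For a variable $X\ne u$, \eqref{eq.rho} gives $\ev_{d+1}X=\ev_d(\rho^{-1}X)$. By induction, $\ev_dX$ is a polynomial in $u_0,\ldots,u_{d-1}$ and the values of the variables under $\ev_0$. This polynomial is homogeneous of weight $\wt X$, each $u_i$ having weight $1$, and its coefficients are elements of $A$ of degree at most $Cd\wt X$. Hence $\ev_dX\in L$ and
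\[
\hgt(\ev_dX)\le C\Bigl(d+1+\sum_{i<d}\hgt(u_i)\Bigr)\le C(d+1)Q^d .
\]
Summing these bounds over the variables and over $i\le d+1$ finishes the proof.
\end{proof}

A direct estimate would give the coordinates of $\Theta_N(F)$ a height of about $NQ^k$. The next proof saves a factor of about $N$ by a change of basis.

\begin{prop}\label{prop.rank}
For all sufficiently large $N$, the image of $\Theta_N$ has $\FF_q$-dimension at most $N^{\delta+2}(\log N)^C$.
\end{prop}

\begin{proof}
Let $Z_0,\ldots,Z_{k-1}$ be indeterminates and put $U_d=u_d+Z_d$. Define $A$-algebra homomorphisms $\pi_d:P_A\to L[Z_d,\ldots,Z_{k-1}]$ by descending induction:
\[
\pi_k=\ev_k,\qquad\pi_dF=(\rho F)(\pi_{d+1}x,\,U_d,\,\pi_{d+1}Y).
\]
By \eqref{eq.rho}, the constant term of $\pi_dF$ is $\ev_dF$. Let $\mathcal A$ be the quotient of $L[Z_0,\ldots,Z_{k-1}]$ by the relations $U_d^Q=\pi_{d+1}v$, that is, by
\begin{equation}\label{eq.relations}
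Z_d^Q=\pi_{d+1}v-\ev_{d+1}v\qquad(0\le d<k).
\end{equation}
The right side involves only $Z_{d+1},\ldots,Z_{k-1}$. So the monomials $\prod_dZ_d^{j_d}$ with $0\le j_d<Q$ form an $L$-basis of $\mathcal A$, and so do the monomials $\prod_dU_d^{j_d}$. In $\mathcal A$ we have $\pi_dF=\sum_jU_d^j\pi_{d+1}(\kappa_jF)$, and therefore
\[
\pi_0F=\sum_{0\le J<Q^k}\ev_k(\kappa_{J,k}F)\prod_dU_d^{j_d}.
\]
It thus suffices to bound the dimension of the image of $P(N,N)$ in $\mathcal A$, which we do in the basis of $Z$-monomials.

Choose $C_0\ge1$ such that $\rho X$ has total degree at most $C_0$ in $\theta$ and the variables, whenever $X$ is a variable or $X=v$. Fix $\fp$ and write $M_d=M_{d,\fp}$. Define radii $R_d=R_{d,\fp}\le1$ by
\[
R_0=1,\qquad R_{d+1}=R_d^Q\,M_{d+1}^{-C_0},
\]
and let $\|\cdot\|$ be the Gauss norm on $L[Z_0,\ldots,Z_{k-1}]$ that extends $|\cdot|_\fp$ and satisfies $\|Z_d\|=R_d$. We claim that
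\begin{equation}\label{eq.norm}
\|\pi_dX-\ev_dX\|\le M_d^{C_0}R_d\qquad(0\le d\le k)
\end{equation}
whenever $X$ is a variable or $X=v$. This is trivial for $d=k$. Suppose it holds for $d+1$. Then the arguments $\pi_{d+1}x$, $U_d$, $\pi_{d+1}Y$ differ from their constant terms by at most $\max(R_d^Q,R_d)=R_d\le1$. These constant terms, and $\theta$, have absolute value at most $M_d$. Substituting into $\rho X$ gives \eqref{eq.norm} for $d$.

By \eqref{eq.norm}, the right side of \eqref{eq.relations} has norm at most $R_d^Q=\|Z_d^Q\|$. So reduction by the relations \eqref{eq.relations} never increases the norm. Also $\|\pi_0X\|\le M_0^{C_0}$ for each variable $X$, so $\|\pi_0F\|\le M_0^{(C_0+1)N}$ for $F\in P(N,N)$. Hence every coordinate $y$ of $\pi_0F$ in the basis of $Z$-monomials satisfies
\[
|y|_\fp\le T_\fp:=M_{0,\fp}^{(C_0+1)N}\prod_{d=0}^{k-1}R_{d,\fp}^{-Q}.
\]
Lemma~\ref{lem.height} gives
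\[
\sum_\fp\log R_{d,\fp}^{-1}=C_0\sum_{i=1}^dQ^{d-i}\sum_\fp\log M_{i,\fp}\le Cd^2Q^d,
\]
and so $\sum_\fp\log T_\fp\le C(N+k^2Q^k)\le CN(\log N)^4$. There are $Q^k\le QN(\log N)^2$ coordinates, and the proposition follows from Lemma~\ref{lem.RR}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.trdeg}}
The first assertion is part of Lemma~\ref{lem.expansion}. Let $\mu=\trdeg_{\Kb}\iota(P)$, and choose $\mu$ variables with algebraically independent images under $\iota$. The elements of $P(N,N)$ that involve only $\theta$ and these variables form an $\FF_q$-space of dimension at least $N^{\mu+1}/C$, on which $\iota$ is injective. For large $N$, the map $\Theta_N$ is injective on this space by Proposition~\ref{prop.nonvanishing}. Proposition~\ref{prop.rank} now gives
\[
N^{\mu+1}\le CN^{\delta+2}(\log N)^C .
\]
Letting $N\to\infty$, we obtain $\mu\le\delta+1$. \qed

\section{Proofs of the main results}\label{sec.proofs}

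\subsection{Proof of Theorem~\ref{thm.main}}
Let $\Bcal$ be the family of functions $I(\bfh;\cdot)$ with $\bfh\in\Hcal^*$. The function $I(\bfh;\cdot)$ is homogeneous of weight $\wt\bfh$, so \eqref{eq.count} is \eqref{eq.words}. By Lemmas~\ref{lem.MGS} and~\ref{lem.reduction}, $\Bcal$ spans $\Gcal^{(r)}$ over $\Kb[g',g]$.

Let $\bw$ be algebraic, and form $\Rcal$ with $c=g(\bw)$. The ring $\Rcal$ is the directed union of the finitely generated domains $\iota(P)$ as $\Wcal$ varies. By Theorem~\ref{thm.trdeg}, the maps $\ev_0$ induce a homomorphism
\[
\ev:\Rcal\to\CC_\infty,\qquad(x,u)\mapsto(g'(\bw),0,t(\bw)),\quad I(\bff)\mapsto I(\bff;\bw).
\]
Its kernel contains $x_r\Rcal$. The ring $\Rcal/x_r\Rcal$ is free over $B/x_rB$ by Proposition~\ref{prop.independent}, so it embeds into $\Rcal\otimes_B\Frac(B/x_rB)$. By Proposition~\ref{prop.domain}, $x_r\Rcal$ is therefore a nonzero prime ideal.

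Suppose that $\ker\ev\ne x_r\Rcal$. For a sufficiently large $\Wcal$ we then have a chain of prime ideals
\[
0\subsetneq x_r\Rcal\cap\iota(P)\subsetneq\ker\ev\cap\iota(P).
\]
This forces $\trdeg_{\Kb}\ev_0(P)\le\trdeg_{\Kb}\iota(P)-2$, contradicting Theorem~\ref{thm.trdeg}. Hence
\[
\ker\ev=x_r\Rcal .
\]
In particular $\ev$ is injective on $B/x_rB=\Kb[x_1,\ldots,x_{r-1},u]$, which is (i).

Let $\LL_0=\Kb(g'(\bw),t(\bw))$, and let $\LL$ be its algebraic closure in $\CC_\infty$. By what we have shown, $\Rcal\otimes_B\LL_0\to\CC_\infty$ is injective. The ring $\Rcal\otimes_B\LL$ is a domain by Proposition~\ref{prop.domain}, and it is integral over $\Rcal\otimes_B\LL_0$. So each of its nonzero ideals meets this subring nontrivially. It follows that
\begin{equation}\label{eq.injective}
\Rcal\otimes_B\LL\longrightarrow\CC_\infty
\end{equation}
is injective, which is (ii).

Every element of $\Gcal^{(r)}[t]$ can be written as $\sum_{\bfh}a_{\bfh}(g',t,g)I(\bfh;\cdot)$ with polynomials $a_{\bfh}$ over $\Kb$. By (i) and (ii), it vanishes at $\bw$ if and only if every $a_{\bfh}(\,\cdot\,,\,\cdot\,,c)$ is the zero polynomial. This proves (iii). If the element is the zero function, the same conclusion holds for every $c\in\Kb^r$ with $c_r\ne0$, so all $a_{\bfh}$ are zero. Thus $\Kb[g',g]$ is a polynomial ring in the $g_i'$ and $g_i$, and $\Bcal$ is a basis. \qed

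\begin{rmk}\label{rmk.rank-one}
Take $r=1$ and $\bw=\wtd\pi$, so that $g_1(\bw)=1$, $t(\bw)=1/\wtd\pi$ and $G_1(\fs;\bw)=\wtd\pi^{-\wt(\fs)}\zeta_A(\fs)$. The space $\Zcal_w$ is spanned by the numbers $\wtd\pi^wF(\wtd\pi)$ with $F\in\Bcal$ and $w-\wt F\in(q-1)\ZZ_{\ge0}$. By (i) and (ii), these numbers, taken for all $w$ together, are linearly independent over $\Kb$. With \eqref{eq.count}, this gives Theorem~\ref{thm.rank-one}.
\end{rmk}

\subsection{Proof of Corollary~\ref{cor.depth-one}}
For $p\nmid s$, $(q-1)\nmid s$ and $e\ge0$, the elements $h=\gamma_s^{p^e}$ are distinct members of $\Hcal$, and $I(h)=I(\gamma_s)^{p^e}$. Expanding exponents in base $p$, we write each monomial in these $I(\gamma_s)$ uniquely as $\prod_hI(h)^{n_h}$ with $0\le n_h<p$. Modulo the $B$-span of shorter words, this equals $\prod_hn_h!\ne0$ times the sum of the $I(\bfh)$ over the words in which each $h$ occurs exactly $n_h$ times and no other letter occurs. Different monomials give disjoint sets of words. So the monomials are linearly independent in $\Rcal\otimes_B\LL$, and the corollary follows from \eqref{eq.injective} and Theorem~\ref{thm.main}(i). \qed

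\subsection{Proof of Theorem~\ref{thm.rank-two}}
The relation \eqref{eq.Goss-expansion} is unitriangular, so the functions $E_2(\fs;(z,1))$ and $\wtd G_2(\fs;z)$ have the same $\CC_\infty$-span. Each $\wtd G_2(\fs;z)$ has its expansion in $K[\![\,\wtd t\,]\!]$ \cite[proof of Proposition~A.7]{CCHT26b}. Applying a $\Kb$-linear projection $\CC_\infty\to\Kb$ to coefficients shows that $\Zcal^{\mathrm{ar}}$ is the $\Kb$-span of the $\wtd G_2(\fs;z)$. Since $\wtd{g_1'}=1$, Lemma~\ref{lem.MGS} gives $\Zcal^{\mathrm{ar}}=\{\wtd F\mid F\in\Gcal^{(2)}\}$. Thus every element of $\Zcal^{\mathrm{ar}}[\,\wtd t\,]$ has the form
\[
\Phi=\sum_{i\ge0}\sum_{F\in\Bcal}a_{i,F}(\wtd g_1,\wtd g_2)\,\wtd t^{\,i}\wtd F,\qquad a_{i,F}\in\Kb[X_1,X_2].
\]

As $j(z)\in\Kb$, we can write $(\wtd\pi z,\wtd\pi)=\lambda\bw$ with $\bw$ algebraic. Put $c=g(\bw)$. For homogeneous $F$ we have $\wtd F(z)=\lambda^{-\wt F}F(\bw)$, and in particular $\lambda^{q-1}=g_1'(\bw)$. By Theorem~\ref{thm.main}, the numbers $\lambda$ and $\wtd t(z)$ are algebraically independent, and the $\wtd F(z)$ with $F\in\Bcal$ are linearly independent over $\Kb(\lambda,\wtd t(z))$. So $\Phi(z)=0$ if and only if every $a_{i,F}$ vanishes at $(c_1y,c_2y^{q+1})$, where $y=\lambda^{1-q}$ is transcendental. The polynomials with this property are the multiples of $X_1^{q+1}-j(z)X_2$ if $c_1\ne0$, and the multiples of $X_1$ if $c_1=0$. \qed

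The same rescaling turns the case $r=2$, $s=1$ of Corollary~\ref{cor.depth-one} into the example stated after Theorem~\ref{thm.rank-two}.

\subsection{Proof of Theorem~\ref{thm.growth}}
All constants in this proof depend only on $q$ and $r$. The polynomial $1-X-\cdots-X^Q$ has a simple zero at $1/\beta_r$ and no other zero with $|X|\le1/\beta_r$. By Theorem~\ref{thm.main}, the number $b_w$ of elements of weight $w$ in $\Bcal$ is asymptotic to a positive multiple of $\beta_r^w$, and the weight $w$ part $\Gcal_w^{(r)}$ of $\Gcal^{(r)}$ has dimension $O(\beta_r^w)$.

Let $\Zcal_w^{(r)}$ be the $\Kb$-span of the functions $E_r(\fs;\cdot)$ of weight $w$. Since $\beta_{r-1}<\beta_r$, formula \eqref{eq.Goss-expansion} and induction on $r$ give $\dim\Zcal_w^{(r)}=O(\beta_r^w)$. This implies the upper bound.

Let $\bw$ be an algebraic multiple of $\bfz$. Let $n_w$ be the dimension of the space of values of $\Zcal_w^{(r)}$ at $\bw$, which by homogeneity is the same as at $\bfz$. If $r=1$, then $n_w\ge b_w$ by Lemma~\ref{lem.MGS} and Theorem~\ref{thm.main}(ii). Let $r\ge2$. We have $\Zcal^{(r-1)}_w\Zcal^{(r-1)}_{w'}\subseteq\Zcal^{(r-1)}_{w+w'}$ by \cite[Theorem~1.6]{CCHT25}, and $g_i'\in\Zcal^{(r-1)}_{q^i-1}$ by \cite[Lemma~2.8 and Remark~2.9]{CCHT26b}. Solving \eqref{eq.Goss-expansion} for the MGS and using Lemma~\ref{lem.MGS}, we find
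\[
\Gcal^{(r)}_w\subseteq\sum_{i=0}^w\Zcal^{(r)}_{w-i}\,\Zcal^{(r-1)}_i .
\]
Evaluating at $\bw$ and applying Theorem~\ref{thm.main}(ii) gives $b_w\le C\sum_{i=0}^wn_{w-i}\beta_{r-1}^i$. As $n_{w-i}=O(\beta_r^{w-i})$, there is a constant $i_0$ such that, for large $w$, the terms with $i>i_0$ contribute at most $b_w/2$. Hence $\max_{i\le i_0}n_{w-i}\ge C_1\beta_r^w$ for large $w$. In every rank, the finitely many remaining $w$ are covered by decreasing $C_1$, since $n_0=1$. \qed

\end{document}
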